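\documentclass[letterpaper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{trace}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\inprod}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Optimal Near-Isometric Dimension Reduction in $\ell_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the number of dimensions needed to embed $n$ points of $\ell_p$ with distortion $1+\eps$, for every $1\le p<2$ and every $\eps$ below an inverse polylogarithm of $n$. It is $\Theta(\min\{n/\eps,n^2\})$. The upper bound is attained by a linear map with one non-zero entry per row, while the lower bound applies to all maps. The lower bound also holds for every $2<p<\infty$. Thus at a precision where Euclidean points fit in polylogarithmic dimension, every other $\ell_p$ needs more than $n$ dimensions. For $\ell_1$ and constant $\eps$ we prove a lower bound of $n^{1-O(\eps\log(1/\eps))}$. These results improve both the $O(n/\eps^2)$ upper bound of Newman and Rabinovich and the $n^{1-O(1/\log(1/\eps))}$ lower bound of Andoni, Charikar, Neiman, and Nguyen.
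\end{abstract}

\section{Introduction}\label{sec:intro}

Euclidean point sets can be compressed to very few dimensions at almost no cost in accuracy:

\begin{lemma}[JL Lemma \cite{JL84}]\label{lem:jl}
For $0<\eps<1$, every set of $n\ge2$ points in $\ell_2$ embeds into $\ell_2^k$ with distortion $1+\eps$ for some $k=O(\eps^{-2}\log n)$.
\end{lemma}

The optimal dimension in Lemma~\ref{lem:jl} is now known for all parameters \cite{LN17,Jain26}. The embedding can also be taken to be linear and sparse: Kane and Nelson \cite{KN14} showed that $O(\eps^{-1}\log n)$ non-zero entries per column suffice, a factor of $1/\eps$ fewer than in a dense matrix.

Much less is known for other norms. Let $k_p(n,\eps)$ be the least $k$ such that every set of at most $n$ points in $\ell_p$ embeds into $\ell_p^k$ with distortion $1+\eps$, by a map which need not be linear. Understanding $k_p$ for $p\neq 2$ is one of the oldest problems in the area; see \cite{Naor18} for a survey. Ball \cite{Ball90} proved that $\binom n2$ dimensions suffice for an isometric embedding, and that order $n^2$ dimensions can be necessary for one when $1\le p<2$. Subspace embedding theorems give $k_p(n,\eps)\le n/\eps^2$ up to logarithmic factors for $p<2$ \cite{BLM89}. Building on \cite{BSS12}, Newman and Rabinovich \cite{NR13} obtained $k_1(n,\eps)=O(n/\eps^2)$.

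Turning to lower bounds, Brinkman and Charikar \cite{BC05} showed that distortion $D$ in $\ell_1$ can require $n^{\Omega(1/D^2)}$ dimensions (see also \cite{LeeN04}). For small distortion, Andoni, Charikar, Neiman, and Nguyen \cite{ACNN11} proved $k_1(n,\eps)\ge n^{1-O(1/\log(1/\eps))}$, and Regev \cite{Regev13} reproved both bounds using entropy. The latter bound becomes linear in $n$ only when $\eps$ is polynomially small. For $1<p<\infty$, $p\ne2$, polynomial lower bounds are known for \emph{linear} maps \cite{CS02,LMN05}, but non-linear maps are far more powerful: a recent preprint \cite{OAI26} proves $k_p(n,\eps)=n^{o(1)}$ for every fixed $\eps$. See \cite{NR26} for other recent work on the impossibility of dimension reduction. For these $p$ we know of no earlier lower bound which is polynomial in $n$ and applies to all maps when $\eps\ge n^{-o(1)}$.

\paragraph{Main Contribution:} For every $1\le p<2$ we prove
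\[
k_p(n,\eps)=\Theta_p\big(\min\{n/\eps,\ n^2\}\big)\qquad\text{whenever }\eps\le c_p(\log n)^{-p}.
\]
The upper bound $O(n/\eps)$ holds for all $\eps$. Its embedding only selects and rescales coordinates, so in this range no map beats the sparsest kind of linear map by more than a constant factor. For $2<p<\infty$ we prove the same lower bound whenever $\eps\le c_p(\log n)^{-2}$, together with an upper bound of $O_p(n\eps^{-2}\log n)$. In particular, for no $p\neq2$ is there an analogue of Lemma~\ref{lem:jl} with dimension $n^{0.99}\cdot\mathrm{poly}(1/\eps)$. For $\ell_1$ we also prove
\[
k_1(n,\eps)=\Omega\big(\eps^{-1}\cdot n^{1-O(\eps\log(1/\eps))}\big)\qquad\text{for all }1/n\le\eps\le1/12,
\]
which reduces the deficit in the exponent of \cite{ACNN11,Regev13} from inverse logarithmic to nearly linear in $\eps$.

\bigskip

By \cite{OAI26}, the first result cannot extend to constant $\eps$ when $p>1$. We do not determine $k_p$ for constant $\eps$, we do not improve \cite{BC05} for large distortion, and for $p>2$ our two bounds differ by a factor of up to $\eps^{-1}\log n$.

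The embeddings are constructed in Section~\ref{sec:upper}, and the lower bounds for all $p\ne2$ are proved in Section~\ref{sec:tight}. Section~\ref{sec:l1} treats constant distortion in $\ell_1$, and Section~\ref{sec:open} lists what remains open.

\subsection{Our Approach}

For the upper bound, we first show that the $\binom n2$ normalized differences of any $n$ points lie in the symmetric convex hull of a set $G$ with $\sum_{g\in G}\|g\|^2=O(n)$. This uses a hierarchy of cluster centers in the spirit of Thorup and Zwick \cite{TZ05}. It then suffices to preserve the Gram matrix of $G$ entrywise. When $m$ coordinates remain, a typical one contributes a matrix of Frobenius norm $O(n/m)$. Partial coloring then removes a constant fraction of the coordinates with entrywise error $O(n/m)$, where preserving the whole span would cost $\sqrt{n/m}$. Sparsifying by repeated partial coloring is a known technique \cite{RR20}. So is the principle, in the setting of graphs, that a fixed list of test vectors can be served at cost $1/\eps$ rather than $1/\eps^2$ \cite{ACKQWZ16,CGPSSW18}.

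The lower bound combines two point sets. The first is a binary \emph{tree} of segments, in which each segment splits into two with disjoint supports. When $p\ne2$, disjointness is the equality case of a four-point inequality of the kind used by Clarkson and by Enflo \cite{Enflo69}. A near-isometry must therefore pass almost all of each coordinate of a parent to a single child. The losses add up over the levels rather than multiply, so each coordinate ends up serving one leaf. At each leaf we attach a \emph{block}, consisting of the rows and columns of a $b\times b$ array with $b=\Theta(1/\eps)$. A block has $O(b)$ points but needs $\Omega(b^2)$ coordinates, and is a robust relative of the example in \cite{Ball90}.

For constant $\eps$ in $\ell_1$ we arrange the leaves along a geodesic. The examples in \cite{BC05,ACNN11} recursively replace every edge by two parallel paths, which wastes a factor of two in the number of points at every level. We subdivide only one of the two paths.

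\section{Conventions and Notation}\label{sec:notation}

Logarithms are to base $2$, $[n]=\{1,\ldots,n\}$, and $t_+=\max\{t,0\}$. The symbol $\E_\pm$ averages over independent choices of all signs written as $\pm$. Constants $c,C>0$ depend only on $p$ and may change from line to line. We write $f_r$ for the $r$th coordinate of a map $f$. By \cite{Ball90}, a finite subset of $\ell_p$ may be assumed to lie in $\ell_p^d$ for some finite $d$, and $k_p(n,\eps)\le\binom n2$.

\begin{definition}
A map $f:X\to\ell_p^k$ is a \emph{$\delta$-embedding} if for all $x,y\in X$,
\[
(1-\delta)\|x-y\|_p^p\le\|f(x)-f(y)\|_p^p\le\|x-y\|_p^p .
\]
\end{definition}

Since $(1+\eps)^{-p}\ge1-p\eps$, an embedding of distortion $1+\eps$ becomes a $p\eps$-embedding after rescaling.

\begin{definition}
The \emph{hull} of a finite set $G$ of vectors is $\{\sum_{g\in G}\theta_g g:\sum_{g}|\theta_g|\le1\}$.
\end{definition}

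For $T=2^L$, the \emph{dyadic intervals} are $[T]$, its two halves, their halves, and so on down to singletons. The halves of $I$ are denoted by $I'$ and $I''$.

\section{Sampling Constructions}\label{sec:upper}

We begin with the structural lemma that underlies both of our embeddings.

\begin{lemma}\label{lem:hull}
For each $s\ge1$ there is a constant $K_s$ with the following property. For any distinct points $z_1,\ldots,z_n$ in a normed space, there is a finite set $G$ of vectors of norm at least $1$ such that $\sum_{g\in G}\|g\|^s\le K_sn$ and the hull of $G$ contains every $u_{ij}=(z_i-z_j)/\|z_i-z_j\|$, $i\neq j$.
\end{lemma}
\begin{proof}
Put $\Delta=\lceil2\cdot10^s\rceil$ and $K_s=2\cdot8^s\Delta$. We use induction on $n$. For $n\le\Delta$, take all the $u_{ij}$.

For $n>\Delta$, let $N_i$ index $\Delta$ nearest points to $z_i$, including $z_i$ itself, and let $\rho_i=\max_{j\in N_i}\|z_i-z_j\|$. Scan the indices in non-decreasing order of $\rho_i$, and declare $i$ a \emph{center} if $N_i$ is disjoint from $N_a$ for all earlier centers $a$. There are at most $n/\Delta$ centers. Every $i$ has a center $c(i)$, possibly itself, with $\rho_{c(i)}\le\rho_i$ and $N_i\cap N_{c(i)}\ne\emptyset$. Hence $\|z_i-z_{c(i)}\|\le2\rho_i$. Let $G'$ be the set given by induction for the centers, and let
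\[
G=\big\{8u_{ij}: j\in N_i\cup\{c(i)\},\ j\ne i\big\}\ \cup\ \{10g:g\in G'\}.
\]
Then $\sum_{g\in G}\|g\|^s\le8^s\Delta n+10^sK_sn/\Delta\le K_sn$.

If $j\in N_i$ or $i\in N_j$, then $u_{ij}$ is clearly in the hull of $G$. Otherwise $\|z_i-z_j\|\ge\max\{\rho_i,\rho_j\}$, and so
\[
u_{ij}=\alpha\, u_{i,c(i)}+\beta\, u_{c(i),c(j)}+\alpha'\, u_{c(j),j}\qquad\text{with }0\le\alpha,\alpha'\le2,\quad0\le\beta\le5,
\]
where a term is omitted if its two indices coincide. As $2/8+5/10+2/8=1$, this vector lies in the hull of $G$.
\end{proof}

We use the following form of the partial coloring lemma. It is the main lemma of \cite{LM15} with starting point $0$, after letting the approximation parameter there tend to zero.

\begin{theorem}[Lovett--Meka \cite{LM15}]\label{thm:lm}
Let $v_1,\ldots,v_N\in\R^m$ and $c_1,\ldots,c_N\ge0$ satisfy $\sum_je^{-c_j^2/16}\le m/16$. Then there is $\xi\in[-1,1]^m$ with at least $m/2$ entries in $\{-1,1\}$ such that $|\inprod{\xi,v_j}|\le c_j\|v_j\|_2$ for all $j$.
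\end{theorem}

The next consequence is essentially due to Spencer \cite{Spencer85}.

\begin{corollary}\label{cor:komlos}
If $a_1,\ldots,a_m\in\R^N$ have Euclidean norm at most $\beta$, then there is $\xi\in[-1,1]^m$ with at least $m/4$ entries equal to $-1$ such that $\|\sum_r\xi_ra_r\|_\infty\le16\beta$.
\end{corollary}
\begin{proof}
Let the $v_j$ be the non-zero rows of the matrix with columns $a_r$, and put $c_j=16\beta/\|v_j\|_2$. Since $e^{-t}\le1/t$,
\[
\sum_je^{-c_j^2/16}\le\sum_j\frac{\|v_j\|_2^2}{16\beta^2}\le\frac m{16}.
\]
Apply Theorem~\ref{thm:lm}, and replace $\xi$ by $-\xi$ if necessary.
\end{proof}

\begin{theorem}\label{thm:upper}
Let $1\le p\le2$ and $0<\eps<1$, and let $X\subset\R^d$ have $n$ points. There are weights $\omega_1,\ldots,\omega_d\ge0$, only $O(n/\eps)$ of which are non-zero, such that for all $x,y\in X$,
\begin{equation}\label{eq:weights}
(1-\eps)\|x-y\|_p^p\le\sum_{r=1}^d\omega_r|x_r-y_r|^p\le(1+\eps)\|x-y\|_p^p .
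\end{equation}
In particular $k_p(n,\eps)=O(n/\eps)$. The implied constants are absolute.
\end{theorem}
\begin{proof}
By Schoenberg's theorem \cite{Schoenberg38}, there is a map $\phi$ from $\R$ to a Hilbert space $H$ with $\|\phi(s)-\phi(t)\|^2=|s-t|^p$. Let $\Phi(x)=(\phi(x_1),\ldots,\phi(x_d))\in H^d$. Apply Lemma~\ref{lem:hull} to $\Phi(X)$ with $s=2$, and write $K=K_2$. Note that $|G|\le Kn$.

For $r\in[d]$ let $M_r=(\inprod{g_r,h_r})_{g,h\in G}$, where $g_r\in H$ is the $r$th component of $g$. This matrix is positive semidefinite, so its Frobenius norm is at most its trace. Put $M(\omega)=\sum_r\omega_rM_r$, so that $\tr M(\one)\le Kn$.

It suffices to find $\omega$ such that every entry of $M(\omega)-M(\one)$ has magnitude at most $\eps$. Indeed, for distinct $x,y\in X$, write $(\Phi(x)-\Phi(y))/\|\Phi(x)-\Phi(y)\|=\sum_g\theta_gg$ with $\|\theta\|_1\le1$. Then
\[
\left|\frac{\sum_r\omega_r|x_r-y_r|^p}{\|x-y\|_p^p}-1\right|=\big|\theta^T(M(\omega)-M(\one))\theta\big|\le\eps .
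\]

Start from $\omega=\one$, and repeat the following step as long as the size $m$ of the support of $\omega$ exceeds $k=512Kn/\eps$. Suppose that the entrywise error so far is at most $\eps$. Then $\tr M(\omega)\le Kn+|G|\le2Kn$. Hence at least $m/2$ indices $r$ in the support have $\omega_r\tr M_r\le4Kn/m$. Apply Corollary~\ref{cor:komlos} to the corresponding matrices $\omega_rM_r$, regarded as vectors, and replace each of these $\omega_r$ by $(1+\xi_r)\omega_r$. The weights stay non-negative, the support shrinks to at most $7m/8$, and each entry of $M(\omega)$ changes by at most $64Kn/m$.

The values of $m$ at which we take a step all exceed $k$ and decrease by a factor of at least $8/7$ each time. Thus after any number of steps the entrywise error is at most
\[
\frac{64Kn}{k}\sum_{j\ge0}(7/8)^j=\eps .
\]
This justifies the supposition at every step and proves \eqref{eq:weights}. The embedding is $x\mapsto(\omega_r^{1/p}x_r)_{r:\omega_r>0}$. With $\eps/3$ in place of $\eps$, its distortion is at most $1+\eps$.
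\end{proof}

For $p>2$ Schoenberg's theorem is unavailable, but Lemma~\ref{lem:hull} still gives a bound that is nearly linear in $n$.

\begin{theorem}\label{thm:upper-large}
For $2<p<\infty$, $n\ge2$ and $0<\eps<1$, we have $k_p(n,\eps)=O_p(n\eps^{-2}\log n)$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:hull} in $\ell_p^d$ with $s=p$. Put $s_r=\sum_{g\in G}|g_r|^p$ and $S=\sum_rs_r\le K_pn$. Each normalized difference $u$ is in the hull of $G$, so $|u_r|^p\le s_r$ for all $r$. If $r$ is drawn with probability $s_r/S$, then $S|u_r|^p/s_r$ has mean $1$ and lies in $[0,S]$. By the Chernoff bound, the average over $O(S\eps^{-2}\log n)$ independent draws is within $\eps/3$ of $1$ for all pairs at once, with positive probability. Keep the drawn coordinates and rescale them accordingly.
\end{proof}

\section{Tightness of analyses}\label{sec:tight}

Throughout this section $1\le p<\infty$, $p\ne2$, and $q=\min\{p,2\}$. Our goal is the following.

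\begin{theorem}\label{thm:lower}
There is $c_p>0$ such that for all $n\ge2$ and $0<\eps\le c_p(\log n)^{-q}$,
\[
k_p(n,\eps)\ge c_p\min\{n/\eps,\ n^2\}.
\]
\end{theorem}

For $p<2$ this matches Theorem~\ref{thm:upper} and the bound $\binom n2$.

Our points have coordinates indexed by $[T]\times[b]\times[b]$, where $T=2^L$. For $I\subseteq[T]$, let $\one_I$ be the indicator vector of $I\times[b]\times[b]$, so that $\|\one_I\|_p^p=|I|b^2$. The proof rests on two lemmas, which we establish in Sections~\ref{sec:small} and~\ref{sec:large}.

\begin{lemma}[Tree]\label{lem:tree}
There is a set $X$ of at most $2T$ points which contains, for each dyadic interval $I$, points $A_I,B_I$ with $B_I-A_I=\lambda_I\one_I$ for some $\lambda_I>0$, and which has the following property. Let $f$ be a $\delta$-embedding of $X$, and put $x_{I,r}=(f_r(B_I)-f_r(A_I))/\lambda_I$. Then for every dyadic $I$ with $|I|\ge2$,
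\[
\sum_r\big(|x_{I,r}|^p-\max\{|x_{I',r}|,|x_{I'',r}|\}^p\big)_+\le C\delta^{1/q}|I|b^2 .
\]
\end{lemma}

\begin{lemma}[Block]\label{lem:block}
There are constants $0<\gamma\le1/8$ and $\Lambda\ge1$, depending only on $p$, with the following property. Given points $A,B$ with $B-A=\lambda\one_{\{t\}}$ and $\lambda>0$, there is a set $Y$ of at most $6b$ points such that, if $b=1$ or $\delta b\le\gamma$, every $\delta$-embedding $f$ of $Y\cup\{A,B\}$ satisfies
\[
\sum_{r:\,|w_r|^p>\Lambda}|w_r|^p\le b^2/4,\qquad\text{where } w=(f(B)-f(A))/\lambda .
\]
\end{lemma}

Given $n\ge8$ and $\delta\ge1/n$, we always take $b=\max\{1,\lfloor\gamma/\delta\rfloor\}$, and let $T$ be the largest power of $2$ with $8bT\le n$. This is possible because $b\le n/8$. Lemma~\ref{lem:block} then applies, and
\begin{equation}\label{eq:params}
L\le\log n,\qquad Tb^2\ge\frac{nb}{16}\ge\frac{\gamma n}{32\delta}.
\end{equation}

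\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By shrinking $c_p$ we may assume that $n$ is large. Put $\delta=\max\{p\eps,1/n\}$. For $c_p$ small and $n$ large we have $\delta+C\delta^{1/q}\log n\le1/4$, where $C$ is the constant of Lemma~\ref{lem:tree}. Take the set of Lemma~\ref{lem:tree}, and for each $t\in[T]$ add the set that Lemma~\ref{lem:block} gives for $A_{\{t\}},B_{\{t\}}$. This makes at most $2T+6bT\le n$ points. Let $f$ be a $\delta$-embedding of them into $\ell_p^k$.

For each coordinate $r$, walk down from $[T]$, always moving to a half $J$ with the larger value of $|x_{J,r}|$. Let $\{t(r)\}$ be the singleton reached. Telescoping along this walk,
\[
|x_{[T],r}|^p-|x_{\{t(r)\},r}|^p\le\sum_{I:\,|I|\ge2}\big(|x_{I,r}|^p-\max\{|x_{I',r}|,|x_{I'',r}|\}^p\big)_+ .
\]
We sum over $r$ and apply Lemma~\ref{lem:tree} on each of the $L$ levels to get
\[
\sum_{r=1}^k|x_{\{t(r)\},r}|^p\ge(1-\delta-C\delta^{1/q}L)\,Tb^2\ge\tfrac34Tb^2 .
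\]
By Lemma~\ref{lem:block}, the terms on the left that exceed $\Lambda$ add up to at most $Tb^2/4$. The other terms add up to at most $\Lambda k$. Hence $k\ge Tb^2/(2\Lambda)$, and \eqref{eq:params} completes the proof.
\end{proof}

\begin{remark}
Since $k_p(n,\eps)$ is non-decreasing in $n$, Theorem~\ref{thm:lower} also gives $k_p(n,\eps)\ge c\min\{n,2^{c\eps^{-1/q}}\}$ for all $n\ge2$ and $0<\eps<1$. Thus in the subpolynomial bound of \cite{OAI26}, the dependence on $1/\eps$ cannot be polynomial.
\end{remark}

We make some reductions for the proof of Lemma~\ref{lem:block}. The case $b=1$ is trivial, as then $|w_r|^p\le1$ for all $r$. So let $b\ge2$ and $\delta b\le\gamma$. After translating and rescaling, we may assume that $A=0$, $f(0)=0$, and $B$ is the all-ones $b\times b$ array. A \emph{row} or \emph{column} will mean the indicator vector of a row or column of this array.

\subsection{Tightness for $1\le p<2$}\label{sec:small}

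For real numbers $t_1,\ldots,t_m$ and coefficients $\sigma_1,\ldots,\sigma_m$ with $\sum_i\sigma_i=0$, define
\[
Q(\sigma,t)=-\sum_{i<j}\sigma_i\sigma_j|t_i-t_j|^p .
\]
It is classical that $Q\ge0$ \cite{Schoenberg38}. We need a quantitative version.

\begin{lemma}\label{lem:bump}
There is $c_0=c_0(p)>0$ such that for all $t_0\in\R$ and $\rho>0$,
\[
Q(\sigma,t)\ge c_0\,\rho^p\Big(\sum_i\sigma_i\big(1-|t_i-t_0|/\rho\big)_+\Big)^2 .
\]
\end{lemma}
\begin{proof}
We may assume $t_0=0$. By scaling, $|t|^p=\kappa\int_\R(1-\cos st)|s|^{-1-p}\,ds$ for some constant $\kappa>0$. Put $F(s)=\sum_j\sigma_je^{\mathrm{i}st_j}$. Since the $\sigma_j$ sum to zero,
\[
Q(\sigma,t)=\frac\kappa2\int_\R|F(s)|^2|s|^{-1-p}\,ds .
\]
Also $(1-|t|/\rho)_+=\int_\R\frac{1-\cos\rho s}{\pi\rho s^2}\,e^{\mathrm{i}st}\,ds$. By Cauchy--Schwarz, the square in the statement is at most
\[
\int_\R|F(s)|^2|s|^{-1-p}\,ds\ \cdot\ \frac{\rho^{-p}}{\pi^2}\int_\R(1-\cos v)^2|v|^{p-3}\,dv .
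\]
The last integral is finite because $p<2$.
\end{proof}

We apply this as follows. Suppose that $x_1,\ldots,x_m$ are vectors such that, in every coordinate, the coefficients $\sigma_i$ attached to each value sum to zero. Then $\sum_{i<j}\sigma_i\sigma_j\|x_i-x_j\|_p^p=0$. For a $\delta$-embedding $f$, write $Q_r=Q(\sigma,(f_r(x_i))_i)\ge0$. Bounding each distance from the appropriate side gives
\begin{equation}\label{eq:defect}
\sum_rQ_r\le\delta\sum_{i<j:\ \sigma_i\sigma_j>0}\sigma_i\sigma_j\|x_i-x_j\|_p^p .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:tree} for $p<2$]
Take $A_I=0$, $B_I=\one_I$ and $\lambda_I=1$, which gives $2T$ points. We may assume $f(0)=0$. Fix $I$ and put $\ell=|I|b^2$. Give coefficient $+1$ to $0$ and $\one_I$, and coefficient $-1$ to $\one_{I'}$ and $\one_{I''}$. By \eqref{eq:defect}, $\sum_rQ_r\le2\delta\ell$.

Let $\rho_r=(|x_{I,r}|-\max\{|x_{I',r}|,|x_{I'',r}|\})_+$. If $\rho_r>0$, then each of $0$, $x_{I',r}$, $x_{I'',r}$ is at distance at least $\rho_r$ from $x_{I,r}$. Lemma~\ref{lem:bump} with $t_0=x_{I,r}$ then gives $Q_r\ge c_0\rho_r^p$. By the mean value theorem and H\"older's inequality, the sum we must bound is at most
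\[
p\sum_r|x_{I,r}|^{p-1}\rho_r\le p\,\ell^{1-1/p}(2\delta\ell/c_0)^{1/p}=C\delta^{1/p}\ell .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:block} for $p<2$]
Let $Y$ consist of the rows, the columns, and their negatives, and take $\gamma=\min\{1/8,c_0/64\}$. Say that a row or column $u$ \emph{matches} coordinate $r$ if $|f_r(u)-w_r|<|w_r|/2$.

We first show that most of the mass of $w$ is on coordinates matched by both a row and a column. Give coefficient $+1$ to each row, $-1$ to $B$, and $-(b-1)$ to $0$. By \eqref{eq:defect},
\[
\sum_rQ_r\le\delta\Big(\binom b2\cdot2b+(b-1)b^2\Big)\le2\delta b^3 .
\]
If $w_r\neq0$ and no row matches $r$, then Lemma~\ref{lem:bump} with $t_0=w_r$ and $\rho=|w_r|/2$ gives $Q_r\ge c_0|w_r|^p/4$. The same holds for columns. So the coordinates that lack a matching row or a matching column contribute at most $16\delta b^3/c_0\le b^2/4$ to $\sum_r|w_r|^p$.

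It remains to show that $|w_r|^p\le\Lambda$ whenever a row $u$ and a column $v$ both match $r$. In this case $f_r(u)$ and $f_r(v)$ have the same sign and magnitude at least $|w_r|/2$. Fix $u$ and $v$.

Suppose first that $p=1$. The numbers $|f_j(u)|+|f_j(v)|-|f_j(u)-f_j(v)|$ are non-negative, and their sum over $j$ is at most $2b-(1-\delta)(2b-2)\le3$. The $r$th of them equals $2\min\{|f_r(u)|,|f_r(v)|\}\ge|w_r|$. Thus $|w_r|\le3$.

Now suppose that $1<p<2$. In a given coordinate $j$, write the images of $\pm u$ as $m\pm y$ and the images of $\pm v$ as $m'\pm z$. Define
\begin{gather*}
D=\E_\pm|m\pm y|^p-|y|^p,\qquad D'=\E_\pm|m'\pm z|^p-|z|^p,\\
W=\E_\pm|m\pm y|^p+\E_\pm|m'\pm z|^p-\E_\pm|m-m'\pm y\pm z|^p .
\end{gather*}
By convexity $D,D'\ge0$. Since $\|u\|_p^p=\|v\|_p^p=b$ and $\E_\pm\|u\pm v\|_p^p\ge2b-1$, summing over all coordinates gives
\begin{equation}\label{eq:sums}
\sum_j D\le\delta b,\qquad\sum_j D'\le\delta b,\qquad\sum_j W\le1+2\delta b .
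\end{equation}
The two-point inequality (see \cite{BCL94}) states that $\E_\pm|y\pm m|^p\ge(y^2+(p-1)m^2)^{p/2}$. Since $s\mapsto s^{p/2}$ is concave, it follows that
\[
D\ge(p-1)\big((y^2+m^2)^{p/2}-|y|^p\big),
\]
and likewise for $D'$. Using Jensen's inequality, and then the fact that increments of a concave function decrease as the base point grows,
\[
\E_\pm|m-m'\pm y\pm z|^p\le(y^2+z^2+2m^2+2m'^2)^{p/2}\le(y^2+z^2)^{p/2}+\frac{2(D+D')}{p-1}.
\]
The same fact gives $|y|^p+|z|^p-(y^2+z^2)^{p/2}\ge(2-2^{p/2})\min\{|y|,|z|\}^p$. Therefore
\[
W+\frac{2(D+D')}{p-1}\ge(2-2^{p/2})\min\{|y|,|z|\}^p\ge0
\]
in every coordinate. By \eqref{eq:sums} the left-hand sides sum to at most $C$. Thus in every coordinate $\min\{|y|,|z|\}^p\le C$ and $D,D'\le1$. Finally, in coordinate $r$ we have $|f_r(u)|^p\le2(|y|^p+D)$ and $|f_r(v)|^p\le2(|z|^p+D')$. Hence $(|w_r|/2)^p\le2C+2$.
\end{proof}

\subsection{Near-tightness for $p>2$}\label{sec:large}

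For $p>2$ the roles of the sides and diagonals of a square are exchanged.

\begin{lemma}\label{lem:square}
Let $u,v$ have disjoint supports, let $B=A+u+v$, and put $\ell=\|u+v\|_p^p$. For a $\delta$-embedding $f$ of $\{A,A+2u,B-2v,B\}$, define
\[
x=f(B)-f(A),\qquad y=\tfrac12\big(f(A+2u)-f(A)\big),\qquad z=\tfrac12\big(f(B)-f(B-2v)\big).
\]
Then
\[
\text{\rm(i)}\ \ \sum_r\big(|x_r|^p-\max\{|y_r|,|z_r|\}^p\big)_+\le C\sqrt\delta\,\ell,\qquad
\text{\rm(ii)}\ \ \sum_r\min\{|y_r|,|x_r-y_r|\}^p\le C\delta\ell .
\]
\end{lemma}
\begin{proof}
Put $m=x-y-z$. The four differences between a point of $\{B-2v,B\}$ and a point of $\{A,A+2u\}$ are $\pm u\pm v$, and the corresponding differences of images are $m\pm y\pm z$. In a given coordinate, let
\[
M=\max\{|y|,|z|\},\quad\mu=\min\{|y|,|z|\},\quad e=\sqrt{m^2+\mu^2},\quad R=\sqrt{M^2+e^2}.
\]
Jensen's inequality gives $R^p\le\E_\pm|m\pm y\pm z|^p$, so $\sum_rR^p\le\ell$. On the other hand, $\sum_r(M^p+\mu^p)\ge(1-\delta)\ell$. Now $R^p\ge M^p+R^{p-2}e^2$, and $\mu^p\le2^{1-p/2}R^{p-2}e^2$ because $2\mu^2\le R^2$. As $2^{1-p/2}<1$, we conclude that
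\[
\sum_rR^{p-2}e^2\le C\delta\ell .
\]
In each coordinate $|x|\le M+\sqrt2e\le\sqrt3R$, so $|x|^p-M^p\le CR^{p-1}e$. Part (i) follows by Cauchy--Schwarz. If $|y|\le|z|$ then $|y|\le e$, and otherwise $|x-y|=|m+z|\le\sqrt2e$. Since $e^p\le R^{p-2}e^2$, part (ii) follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tree} for $p>2$]
Start with $A_{[T]}=0$, $B_{[T]}=\one_{[T]}$ and $\lambda_{[T]}=1$. Given the segment for $I$, put $u=\lambda_I\one_{I'}$ and $v=\lambda_I\one_{I''}$, and set
\[
(A_{I'},B_{I'})=(A_I,A_I+2u),\qquad(A_{I''},B_{I''})=(B_I-2v,B_I),\qquad\lambda_{I'}=\lambda_{I''}=2\lambda_I .
\]
Each of the $T-1$ splits adds two points, for a total of at most $2T$. The required inequality is Lemma~\ref{lem:square}(i) divided by $\lambda_I^p$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:block} for $p>2$]
For each row or column $u$, put the points $2u$, $-2u$ and $2u-B$ into $Y$. Define $\tilde u=(f(2u)-f(-2u))/4$, so that $\|\tilde u\|_p^p\ge(1-\delta)b$.

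Let $u,v$ be two distinct rows or columns. The four vectors $(f(\pm2u)-f(\pm2v))/2$ have the form $m\pm\tilde u\pm\tilde v$ for some $m$. By Jensen's inequality and the convexity of $s\mapsto s^{p/2}$,
\[
\E_\pm|m_r\pm\tilde u_r\pm\tilde v_r|^p\ge(\tilde u_r^2+\tilde v_r^2)^{p/2}\ge|\tilde u_r|^p+|\tilde v_r|^p+(2^{p/2}-2)\min\{|\tilde u_r|,|\tilde v_r|\}^p .
\]
The left-hand sides sum to at most $\E_\pm\|u\pm v\|_p^p$. This equals $2b$ if $u,v$ are disjoint, and $2b+2^{p-1}-2$ otherwise. Hence
\begin{equation}\label{eq:overlap}
\sum_r\min\{|\tilde u_r|,|\tilde v_r|\}^p\le\begin{cases}C\delta b&\text{for two rows or two columns,}\\ C&\text{for a row and a column.}\end{cases}
\end{equation}

Next we relate $\tilde u$ to $w$. Let $y=f(2u)/2$ and $y'=-f(-2u)/2$, so that $\tilde u=(y+y')/2$. Clarkson's inequality gives
\[
\|\tilde u\|_p^p+\|y-\tilde u\|_p^p\le\tfrac12\big(\|y\|_p^p+\|y'\|_p^p\big)\le b,
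\]
so $\|y-\tilde u\|_p^p\le\delta b$. Combining this with Lemma~\ref{lem:square}(ii), applied to $u$ and $v=B-u$, yields
\begin{equation}\label{eq:link}
\sum_r\min\{|\tilde u_r|,|w_r-\tilde u_r|\}^p\le C\delta b^2 .
\end{equation}

Let $g_r$ be the maximum of $|\tilde u_r|$ over all rows $u$. In each coordinate, every other row is the smaller member of the pair that it forms with a maximizing row. So by \eqref{eq:overlap},
\[
\|g\|_p^p\ge(1-\delta)b^2-C\delta b^3\ge(1-C\gamma)b^2 .
\]
Put $h_r=\min\{g_r,|g_r-|w_r||\}$. Summing \eqref{eq:link} over the rows gives $\|h\|_p^p\le C\gamma b^2$. Let $J$ be the set of $r$ with $|g_r-|w_r||<g_r$, and let $w_J$ be $w$ with its entries outside $J$ set to zero. Then $h_r=|g_r-|(w_J)_r||$ for all $r$, and thus $\|w_J\|_p\ge\|g\|_p-\|h\|_p$. For $\gamma$ small enough, this gives $\|w_J\|_p^p\ge\frac78b^2$.

Since $\|w\|_p^p\le b^2$, the coordinates outside $J$ contribute at most $b^2/8$ to $\sum_r|w_r|^p$. For each $r\in J$, some row $u$ has $|\tilde u_r|>|w_r|/2$. The same argument applies to columns. Thus, apart from coordinates contributing at most $b^2/4$ in total, each $r$ has a row $u$ and a column $v$ with $\min\{|\tilde u_r|,|\tilde v_r|\}>|w_r|/2$. For such $r$, \eqref{eq:overlap} gives $|w_r|^p\le2^pC$.
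\end{proof}

\section{Constant distortion in $\ell_1$}\label{sec:l1}

The tree of Lemma~\ref{lem:tree} can lose an $\eps$ fraction of its mass on each level, so it is useful for only about $1/\eps$ levels when $p=1$. Along a geodesic in $\ell_1$ the mass is conserved, and we can use all $\log n$ levels. Below, $H$ is the binary entropy function, so $H(6\eps)=O(\eps\log(1/\eps))$.

\begin{theorem}\label{thm:l1}
There is an absolute constant $c>0$ such that for $1/n\le\eps\le1/12$,
\[
k_1(n,\eps)\ge c\,\eps^{-1}n^{1-H(6\eps)} .
\]
\end{theorem}
\begin{proof}
Put $\delta=\eps$, and choose $b$ and $T$ as in \eqref{eq:params}. Let $P_t=\one_{[t]}$ for $0\le t\le T$. For each dyadic interval $I=\{s+1,\ldots,t\}$ with $|I|\ge2$ and right half $I''$, add the point $Z_I=P_s+\one_{I''}$. For each $t\in[T]$, add the set that Lemma~\ref{lem:block} gives for $P_{t-1},P_t$. There are at most $2T+6bT\le n$ points. Let $f$ be a $\delta$-embedding of them into $\ell_1^k$, and define
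\[
a_{r,t}=|f_r(P_t)-f_r(P_{t-1})|,\qquad a_{r,I}=\sum_{t\in I}a_{r,t}.
\]
We call $a_{r,t}$ the \emph{mass} of the pair $(r,t)$. The total mass is at least $(1-\delta)Tb^2$.

Fix $I$ as above, and let $m=(s+t)/2$ and $\ell=|I|b^2$. For real numbers $\alpha,\beta,\mu,\zeta$, the distance from $\zeta$ to the interval between $\alpha$ and $\beta$ is $\frac12(|\zeta-\alpha|+|\zeta-\beta|-|\alpha-\beta|)$. Therefore
\[
|\mu-\zeta|\le\max\{|\mu-\alpha|,|\mu-\beta|\}+\tfrac12\big(|\zeta-\alpha|+|\zeta-\beta|-|\alpha-\beta|\big).
\]
Apply this to the $r$th coordinates of $f(P_s),f(P_t),f(P_m),f(Z_I)$ respectively, and sum over $r$. The point $Z_I$ is at distance $\ell$ from $P_m$, and at distance $\ell/2$ from both $P_s$ and $P_t$. We obtain
\[
(1-\delta)\ell\le\sum_r\max\{a_{r,I'},a_{r,I''}\}+\delta\ell/2 .
\]
Since $\sum_r(a_{r,I'}+a_{r,I''})\le\ell$, it follows that
\begin{equation}\label{eq:light}
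\sum_r\min\{a_{r,I'},a_{r,I''}\}\le\tfrac32\delta|I|b^2 .
\end{equation}

For each $r$ and $I$, call the half $J$ of $I$ with the smaller $a_{r,J}$ \emph{light for $r$}, breaking ties arbitrarily. Let $\nu(r,t)$ be the number of dyadic intervals that contain $t$ and are light for $r$. Summing \eqref{eq:light} over $I$ gives
\[
\sum_{r,t}a_{r,t}\,\nu(r,t)\le\tfrac32\delta LTb^2 .
\]
Hence the pairs with $\nu(r,t)>6\delta L$ have mass at most $Tb^2/4$. By Lemma~\ref{lem:block}, so do the pairs with $a_{r,t}>\Lambda$. The remaining pairs have mass at least $(1/2-\delta)Tb^2\ge Tb^2/4$.

For fixed $r$, a leaf $t$ is determined by the set of levels on which its path takes the light half. Thus the number of remaining pairs is at most
\[
k\sum_{i\le6\delta L}\binom Li\le k\,2^{LH(6\delta)}\le k\,n^{H(6\eps)} .
\]
Each has mass at most $\Lambda$. So $k\ge Tb^2n^{-H(6\eps)}/(4\Lambda)$, and the theorem follows from \eqref{eq:params}.
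\end{proof}

\section{Open Problems}\label{sec:open}

The factor $\log(1/\eps)$ in Theorem~\ref{thm:l1} arises because a coordinate may divert an $\eps$ fraction of its mass to the light half on every level. We suspect that this freedom can be exploited for every point set.

\begin{conjecture}
There is $c>0$ such that for each sufficiently small fixed $\eps$ and all large $n$, $k_1(n,\eps)\le n^{1-c\eps\log(1/\eps)}$.
\end{conjecture}

For $1<p<\infty$, $p\ne2$, the dimension is $n^{o(1)}$ at constant precision by \cite{OAI26}, and exceeds $n$ at precision $c(\log n)^{-\min\{p,2\}}$ by Theorem~\ref{thm:lower}. We do not know where in between it becomes polynomial. A separate gap concerns the dependence on $\eps$ beyond this point, which Theorems~\ref{thm:upper-large} and~\ref{thm:lower} determine only up to a square when $p>2$.

\bigskip

\noindent\textbf{Question:} For $p>2$ and $\eps\le c_p(\log n)^{-2}$, is $k_p(n,\eps)=O_p(n/\eps)$, or is a higher power of $1/\eps$ necessary?

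\end{document}
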